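# The anisotropic Calderón problem and monotonicity tests for $C^{1,1}$ conductivities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Current-voltage measurements cannot distinguish an anisotropic conductivity from its image under a change of variables that fixes the measured boundary. In dimension $n\ge3$, this was recently shown to be the only ambiguity for infinitely smooth conductivities.

We prove the same for conductivities of class $C^{1,1}$, in every dimension $n\ge 3$ and with data on an arbitrary boundary patch. One of the two conductivities may even be of class $C^{1,\alpha}$, for any $\alpha>0$. We also obtain a converse of the linearized monotonicity test for anisotropic conductivities that needs no definiteness assumption.

## 1. Introduction

We study to what extent electrical boundary measurements determine an anisotropic conductivity. Let $\Omega\subset\mathbb R^n$, $n\geq3$, be a bounded domain with smooth boundary and outer normal $\nu$, and let $S\subseteq\partial\Omega$ be nonempty and relatively open. The measurements are described by the local Neumann-to-Dirichlet operator $\Lambda(\sigma):g\mapsto u^g_\sigma|_S$, where
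$$\nabla\cdot\sigma\nabla u^g_\sigma=0\ \text{ in }\Omega,\qquad \nu\cdot\sigma\nabla u_\sigma^g=g\chi_S\ \text{ on }\partial\Omega .$$
If $\Psi$ is a bi-Lipschitz homeomorphism of $\overline\Omega$ with $\Psi|_S=\mathrm{id}$, then $\sigma$ and
$$\Psi_*\sigma=\frac{D\Psi\,\sigma\,D\Psi^T}{|\det D\Psi|}\circ\Psi^{-1}$$
give the same measurements. The anisotropic Calderón problem asks whether the converse holds.

Our results are as follows (see Theorems 4.4 and 4.5). Let $\sigma_0\in C^{1,1}(\overline\Omega)$ and $\sigma\in C^{1,\alpha}(\overline\Omega)$, $\alpha>0$, be matrix-valued conductivities.

**(a)** $\Lambda(\sigma)=\Lambda(\sigma_0)$ holds if and only if $\sigma=\Psi_*\sigma_0$ for some $\Psi$ as above.

**(b)** Let $K\subset\Omega$ be compact with $\Omega\setminus K$ connected. If, for some $\beta>0$,
$$\Lambda(\sigma_0)+\beta\Lambda'(\sigma_0)\chi_K\le\Lambda(\sigma)\le\Lambda(\sigma_0)-\beta\Lambda'(\sigma_0)\chi_K,\tag{1.1}$$
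then there is an embedding $\Psi:\Omega\setminus K\to\Omega$, fixing $S$, with $\sigma=\Psi_*\sigma_0$ on its image.

Inequality (1.1) is the linearized monotonicity test of Harrach and Ullrich [8]. They showed for scalar conductivities that it decides whether $K$ contains the inclusions, provided the contrast has a local definiteness property. Garde, Johansson and Zacharopoulos [6] treat anisotropic inclusions under a definiteness condition near the outer inclusion boundary. Statement (b) identifies what the test detects when no such condition is imposed, and (a) is essentially the case $K=\emptyset$.

For scalar conductivities and full data, uniqueness in dimension $n\ge3$ is due to Sylvester and Uhlmann [21]. It was extended to $C^1$ and Lipschitz conductivities in [7, 4], and a recent preprint treats some Hölder classes in dimension three [16]. The preprint [19] gives a bounded measurable counterexample. For anisotropic conductivities, the planar problem was solved in [2], and the real-analytic problem in higher dimensions in [13, 12]. Rigidity near Euclidean and conformally Euclidean metrics is shown in [14, 17].

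The closest earlier result is the 2026 preprint of OpenAI [18], which proves anisotropic uniqueness from the local Dirichlet-to-Neumann map for $C^\infty$ metrics. Its proof matches complete boundary jets and controls the difference of the metrics together with several of its derivatives. In the other direction, unique continuation fails below Lipschitz regularity, and there are Hölder continuous counterexamples to anisotropic uniqueness with local data [5]. Our assumptions do not depend on the dimension, and the assumption on $\sigma$ is arbitrarily close to the Lipschitz threshold. We do not settle the case in which both conductivities are less regular than $C^{1,1}$.

The outline of our proof is that of [18]: solutions of one equation are transferred to solutions of the other, the transfer reproduces harmonic coordinates, and a bootstrap argument shrinks its range of dependence to zero. We use no result of [18]. The main new tool is a Carleman estimate for functions with values in the dual of a solution space. It involves only one metric, needs only bounded curvature, and tolerates perturbations that are small in $L^\infty$. We prove it by adapting Hörmander's $L^2$ method [9] to two commuting Laplacians on a product of negatively curved manifolds. An elliptic system for finitely many moments then converts this $L^2$ information into $L^p$ information with an arbitrarily small loss.

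Section 2 fixes the setting and introduces Green operators. Section 3 contains the weighted estimates, and Section 4 the main results. The appendix collects the required properties of the distance function.

## 2. Basic notations and Green operators

### 2.1. The mathematical setting

A *conductivity* is a bounded, measurable, symmetric, uniformly positive definite matrix field. The operator $\Lambda(\sigma)$ is self-adjoint on $L^2_\diamond(S)$, the space of $L^2$-functions with mean zero. Operator inequalities refer to quadratic forms, and
$$\langle g,(\Lambda'(\sigma_0)\chi_K)g\rangle=-\int_K|\nabla u^g_{\sigma_0}|^2\,dx .$$
If $\Psi_*\gamma_1=\gamma_2$, then $|\det D\Psi|^{n-2}=\det\gamma_1/\det(\gamma_2\circ\Psi)$. Since $n\ge 3$, it follows that
$$|D\Psi|+|(D\Psi)^{-1}|\le C,\tag{2.1}$$
where $C$ depends only on the ellipticity bounds.

We write $B_r$ for the ball of radius $r$ about $0$, and put $B=B_1$ and $B_r^\pm=B_r\cap\{\pm x_n>0\}$. Schauder, $W^{2,p}$ and De Giorgi–Moser estimates are used without comment.

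We also use propagation of smallness [1]. If $\gamma$ is Lipschitz on a domain $O$, $Y\subset O$ is compact and $O_0\subset O$ is a ball, then solutions of $\nabla\cdot\gamma\nabla u=0$ satisfy
$$\sup_Y|u|\le C\Big(\sup_{O_0}|u|\Big)^{\theta}\Big(\sup_O|u|\Big)^{1-\theta}.\tag{2.2}$$
Here $C$ and $\theta\in(0,1)$ depend only on the sets and on the ellipticity and Lipschitz bounds. In particular, unique continuation holds. It also holds across a smooth interface between two Lipschitz conductivities, since a solution vanishing on one side has zero Cauchy data on the interface.

### 2.2. Green operators

**Definition 2.1.** Let $L=-\nabla\cdot\gamma\nabla$ on an open set $O$. A *Green operator* for $\gamma$ is a symmetric continuous linear map $G:H^{-1}_c(O)\to H^1_{\rm loc}(O)$ with $LG=\mathrm{id}$. Two Green operators *agree on* an open set $O_0$ if $G_1f=G_2f$ on $O_0$ for all $f\in C_c^\infty(O_0)$.

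Green operators can be restricted to open subsets and transported by bi-Lipschitz maps.

**Lemma 2.2.** *Let $G$ be a Green operator for $\gamma$ on $O$.*

*(a) We have $GLv=v$ for $v\in H^1_c(O)$. Locally, $G$ has a symmetric kernel with $|G(x,y)|\le C|x-y|^{2-n}$.*

*(b) Assume that $O$ is connected, that unique continuation holds, and that $\gamma$ is $C^{1,\alpha}$ near $p$. If $O_0\subset O\setminus\{p\}$ is open and nonempty, then there is $\mathbf f\in C_c^\infty(O_0)^n$ with $\det D(G\mathbf f)(p)\ne0$.*

*Proof.* (a) Symmetry gives $\langle f,GLv\rangle=\langle Lv,Gf\rangle=\langle f,v\rangle$. The Dirichlet Green operator $G^D$ of a ball satisfies the kernel bound [15]. The difference $G-G^D$ is symmetric and takes values in the solutions. Locally it therefore maps $L^2$ to $L^\infty$, by duality $L^1$ to $L^2$, and hence $L^1$ to $L^\infty$.

(b) Otherwise there is $\xi\neq0$ with $\xi\cdot\nabla Gf(p)=0$ for all $f\in C_c^\infty(O_0)$. By (a), the functional $f\mapsto\xi\cdot\nabla Gf(p)$ is represented on $O\setminus\{p\}$ by a solution, which vanishes by unique continuation. Take $f=L(\chi u)$, where $\chi$ is a cutoff equal to $1$ near $p$ and $u$ is a local solution with $\xi\cdot\nabla u(p)\ne0$. This gives a contradiction. ∎

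**Definition 2.3.** Conductivities $\gamma_1,\gamma_2$ on $B_r$ form a *matching pair* if $\gamma_1\in C^{1,1}(\overline{B_r})$, $\gamma_2|_{B_r^+}\in C^{1,\alpha}(\overline{B_r^+})$ with $0<\alpha<1$, $\gamma_2=\gamma_1$ on $B_r^-$, and they have Green operators $G_1,G_2$ that agree on $B_r^-$.

**Lemma 2.4.** *Given a matching pair, we can shrink the ball and transform $\gamma_2$ by a bi-Lipschitz map, equal to the identity on $\{x_n\le0\}$, to obtain a matching pair with two further properties. The conductivity $\gamma_2$ is Lipschitz, and there is a coordinate map $X=(X^1,\dots,X^n)$ with $L_1X=L_2X=0$.*

*Proof.* Choose $X_j=G_j\mathbf f$ with $\mathbf f\in C_c^\infty(B_r^-)^n$ and $DX_1(0)$ invertible. Then $X_2=X_1$ on $B_r^-$. By boundary regularity for the Dirichlet problem, $X_2$ is $C^{2,\alpha}$ on $\{x_n\geq0\}$ near $0$.

The transmission conditions give $DX_2^+=DX_1\,A$ on $\{x_n=0\}$, where $A$ fixes tangential vectors and maps $\gamma_2^+e_n$ to $\gamma_1e_n$. Hence $X_1^{-1}\circ X_2$ is bi-Lipschitz near $0$, and it is a $C^{2,\alpha}$ diffeomorphism on the upper side. After transforming $\gamma_2$ by this map, $X=X_1$ solves both equations. The transmission condition now reads $\gamma_2^+e_n=\gamma_1e_n$.

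The remaining entries follow from the usual symbol calculation, cf. [10]. Take any interface point as the origin. For $f\in C_c^\infty(\mathbb R^{n-1})$, let $f_t$ be the surface source $f(x'/t)$. It is a limit of sources in $B_r^-$, so $G_1f_t$ and $G_2f_t$ have the same trace. By Lemma 2.2(a), the functions $t^{-1}(G_jf_t)(tx)$ are $O((1+|x|)^{2-n})$. As $t\to0$, they converge to the decaying solutions of the two-layer problems with frozen coefficients. The traces of these solutions have Fourier transforms $\hat f/(\lambda_{\gamma_1}+\lambda_{\gamma_j^+})$, where
$$\lambda_\gamma(\xi)^2=(\gamma e_n\cdot e_n)(\gamma\xi\cdot\xi)-(\gamma e_n\cdot\xi)^2,\qquad \xi\perp e_n.$$
Thus $\lambda_{\gamma_2^+}=\lambda_{\gamma_1}$, and so $\gamma_2^+=\gamma_1$ on the interface. ∎

## 3. Weighted estimates for functionals on solutions

### 3.1. A Carleman estimate

Fix $N>1$ and $\epsilon\in(0,10^{-3})$, with $\epsilon$ below a threshold depending only on $n$. Define $h$ by
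$$h(0)=h'(0)=0,\qquad h''(r)=(1+r^2/\lambda^2)^{-(1+\epsilon)/2},$$
where $\lambda$ is a large constant chosen below. Note that $h'$ is bounded.

A last parameter $\epsilon_0$ is taken small in terms of $n,N,\epsilon,\lambda$. Constants, including those in $\lesssim$ and $\asymp$, are independent of $\epsilon_0$ and of the functions $g,q,\psi$ below. The symbol $o(1)$ refers to $\epsilon_0\to0$.

On $B$, consider a metric $g$ and an operator
$$\mathcal L=\Delta_g+q,\qquad \|g-I\|_{C^{1,1}}+\|q\|_{L^\infty}\le\epsilon_0 .$$
We call $\psi\in C^\infty(B)$ *admissible* if $\rho=e^{-\psi}$ tends to $0$ at $\partial B$ and
$$\rho\le\epsilon_0,\qquad |D^j\psi|\le\rho^{-\epsilon}\ \ (j=1,2,3),\qquad D^2\psi\ge\tfrac13(1+|D\psi|)I .\tag{3.1}$$
Let $d$ be the distance of the metric $\tilde g=\rho^{-2}g$, let $H=h(d)$, and put
$$|U|_y^2=\rho(y)^{2-n}\int_B\rho(x)^{-2}U(x)^2e^{-H(x,y)}\,dV_g(x).$$
This norm measures $U$ essentially within Euclidean distance $\rho(y)$ of $y$. The norms for $y$ and $y'$ are uniformly equivalent if $d(y,y')\le1$. We show in the appendix that
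$$\big|\,|\cdot-y|^k\big|_y\le C_k\,\rho(y)^k\qquad(k\geq0).\tag{3.2}$$

Let $\mathcal U$ be the Hilbert space of solutions of $\mathcal LU=0$ in $B$ with finite norm. We also write $|\cdot|_y$ for the dual norm on $\mathcal U^*$.

**Theorem 3.1.** *For admissible $\psi$ and compactly supported $F\in H^2(B;\mathcal U^*)$,*
$$\int_B\rho^{2-2N}\sum_{j=0}^2|\rho^jD^jF(y)|_y^2\,dy\lesssim\int_B\rho^{-2N}|\rho^2\mathcal LF(y)|_y^2\,dy .$$

The proof is completed at the end of Section 3.3. We represent $F$ by a kernel on $B\times B$ and estimate a kernel of minimal norm.

### 3.2. An estimate on the product

In this subsection, gradients, Laplacians and volumes refer to $\tilde g$. The indices $1,2$ refer to the variables $x,y$. For example, $\rho_1=\rho(x)$ and $\rho_2=\rho(y)$. We have
$$\rho^{(n+2)/2}\mathcal L\,\rho^{-(n-2)/2}=A:=\Delta+\tilde q,\qquad|\tilde q|\lesssim\rho^{2-2\epsilon}.$$
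Put
$$\tau=d\,\rho_2^{0.9},\qquad\omega_j=\rho_j^2\min(1+d,\rho_j^{-0.9}),\qquad\phi=(2N-n-2\epsilon)\psi(y).$$
Let $\Pi$ be parallel transport from $y$ to $x$. The superscript $\perp$ denotes the component orthogonal to the connecting geodesic. The following lemma is proved in the appendix.

**Lemma 3.2.** *Let $g$ be smooth. Then $\tilde g$ is complete, its sectional curvatures lie in $[-C\rho^{2-2\epsilon},-c\rho^2]$, and $|\nabla_j^2d|\lesssim1/d+o(1)$. Moreover:*

*(a) On $\{\tau\le3\}$ we have $\rho_1\asymp\rho_2=:\rho$ and*
$$0\le\Delta_jd-\tfrac{n-1}d\lesssim\rho^{2-2\epsilon}d,\qquad|\nabla\Pi|\lesssim\rho^{2-2\epsilon}d,\qquad|\Delta_1d-\Delta_2d|\le o(1)\rho^2d,$$
$$\nabla^2H(\xi,\xi)\ge h''|\xi_1-\Pi\xi_2|^2+c\rho^2d\,h'\big(|\xi_1^\perp|^2+|\xi_2^\perp|^2\big).$$

*(b) There is a function $\varphi$ with $\nabla\varphi=\nabla H+o(1)$ and $|\nabla^2\varphi|\lesssim1$ such that $\varphi-H-\phi$ is bounded, vanishes on $\{\tau\le\frac12\}$, and has first and second derivatives $O(\rho^{0.6})$ on $\{\tau\le3\}$.*

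*(c) On $\{\tau\ge1\}$ we have $\omega_j\asymp\rho_j^{1.1}$ and*
$$\nabla^2\varphi(\xi,\xi)\ge\sum_j\omega_j\big(c|\xi_j^\perp|^2-o(1)|\xi_j|^2\big),\qquad|\nabla_i\nabla_j\varphi|^2+|\nabla_i\Delta_j\varphi|\lesssim(\rho_i\rho_j)^{0.6}.$$

For $g\in C^{1,1}$, the weight $\varphi$ is defined by the same formula, given in the appendix.

Let $d\mu=e^\varphi dV(x)dV(y)$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. The formal adjoint of $A_j$ is $T_j=e^{-\varphi}A_je^\varphi$. We write $[v]_k^2=\sum_{l\le k}|\nabla^lv|^2$, and $\partial_+=D_x+D_y$ for the Euclidean derivative along the diagonal. For $u=(u_1,u_2)$ put
$$Q(u)=\|A_1u_1+A_2u_2\|^2+\|T_2u_1-T_1u_2\|^2,$$
$$\mathcal E(u)=\sum_{i,j}\|T_iu_j\|^2+\sum_j\int\omega_j[u_j]_2^2\,d\mu+\int_{\tau\le1}\frac{\rho^{2+2\epsilon}|\partial_+u_2|^2}{(1+d)^2}\,d\mu .$$

**Proposition 3.3.** *For $u\in C_c^\infty(B\times B)^2$,*
$$\mathcal E(u)\lesssim Q(u)+\int\rho_2^{2-2\epsilon}u_2^2\,d\mu .$$

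*Proof.* Until the last step we assume that $g$ is smooth.

**(a) An identity.** Suppose first that $\tilde q=0$. Put $V_i=\Delta_i\varphi+|\nabla_i\varphi|^2$, so that $T_i=\Delta_i+2\nabla_i\varphi\cdot\nabla_i+V_i$. The product rule, together with Bochner's formula when $i=j$, gives
$$[\Delta_j,T_i]v=4e^{-\varphi}\operatorname{div}_i\big(e^\varphi(\nabla_i\nabla_j\varphi)\nabla_jv\big)+2\nabla_i\Delta_j\varphi\cdot\nabla_iv-2\nabla_j\Delta_i\varphi\cdot\nabla_jv+(\Delta_jV_i)v .$$
Expanding the squares yields $Q=\sum\|T_iu_j\|^2-\sum\langle[\Delta_j,T_i]u_j,u_i\rangle$. With $\mathbf Du=(\nabla_1u_1,\nabla_2u_2)$ we obtain
$$Q(u)=\sum_{i,j}\|T_iu_j\|^2+4\int\nabla^2\varphi(\mathbf Du,\mathbf Du)\,d\mu-\mathcal R,\tag{3.3}$$
where
$$\mathcal R=\int\Big(\sum_{i,j}(\Delta_jV_i)u_iu_j+u_2Zu_1-u_1Zu_2\Big)d\mu,\qquad Z=2\nabla_2\Delta_1\varphi\cdot\nabla_2-2\nabla_1\Delta_2\varphi\cdot\nabla_1 .$$
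A potential $\tilde q$ affects only the commutators with $i=j$. It changes $\mathcal R$ by $O\big(\sum_j\int\rho_j^{2-2\epsilon}[u_j]_1^2d\mu\big)$.

**(b) Two auxiliary inequalities.** The operator $T_1+T_2$ is uniformly elliptic on unit balls. If $w$ is a positive weight whose values on each unit ball are comparable, then
$$\int w[v]_2^2\,d\mu\lesssim\int w\big(v^2+|(T_1+T_2)v|^2\big)d\mu.\tag{3.4}$$

Next, there is $d_0$ such that, for $v$ supported in $\{d\geq d_0\}$,
$$\int\omega_jv^2\,d\mu\lesssim\int\omega_j|\nabla_j^\perp v|^2\,d\mu+\|T_jv\|^2.\tag{3.5}$$
To see this, fix the other variable, and put $f=e^\varphi v$, $\partial_r=\nabla_jd$ and $Y=\omega_je^{-\varphi}\partial_r$. Rellich's identity gives
$$\int\Delta_jf\;Yf\,dV=\int\omega_je^{-\varphi}\Big(\tfrac{h'}2\big(|\partial_rf|^2-|\nabla_j^\perp f|^2\big)+O\big(d_0^{-1}+o(1)\big)|\nabla_jf|^2\Big)dV.$$
In $L^2(\omega_je^{-\varphi}dV)$, this bounds $\partial_rf$ by $\nabla_j^\perp f$ and $\Delta_jf$. The identity $\int\operatorname{div}(f^2Y)\,dV=0$ bounds $f$ by $\partial_rf$. Since $\nabla_j^\perp\varphi$ and $\tilde q$ are $o(1)$, (3.5) follows.

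**(c) Functions supported in $\{\tau\ge1\}$.** In $\mathcal R$ we expand $\Delta_j|\nabla_i\varphi|^2$ by Bochner's formula and integrate the term $\Delta_j\Delta_i\varphi$ by parts once. Lemma 3.2(c) gives
$$|\mathcal R|\lesssim\sum_j\int\rho_j^{1.2}[u_j]_1^2\,d\mu\le o(1)\,\mathcal E(u).$$
Thus (3.3)–(3.5) imply $\mathcal E(u)\lesssim Q(u)$.

**(d) Functions supported in $\{\tau\le2\}$.** We first replace $\varphi$ by $H$ and $\tilde q$ by $0$. Steps (a) and (b) remain valid. Put
$$s=u_1+u_2,\quad t=u_1-u_2,\quad\nabla_+=\nabla_1+\Pi\nabla_2,\quad\nabla_-=\tfrac12(\nabla_1-\Pi\nabla_2).$$
The vector field $\Xi=\nabla_2d\cdot\nabla_2-\nabla_1d\cdot\nabla_1$ satisfies $\Xi d=0$ and $|\Xi t|\le|\nabla_+t|$.

Let $\Delta_0=\partial_r^2+\frac{n-1}r\partial_r$, $b=\Delta_0h$ and $V=b+h'^2$. Since $n\geq3$, we have for large $\lambda$
$$b\ge3h'',\qquad b+h'^2\ge\tfrac12(1+h'^2),\qquad|h'''|+|b'|+|\Delta_0b|\le Ch''/\lambda,$$
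$$\Delta_0V=2h''b+2h'h'''+\Delta_0b.$$
Here and below, constants that multiply $1/\lambda$ are independent of $\lambda$.

Call a term *negligible* if it is bounded by $o(1)\int(h''[s]_2^2+\omega_2[u]_2^2)\,d\mu$. Since $d\lesssim\rho^{-0.9}$, the integral $\int\rho^{2-2\epsilon}(1+d)[s]_2[u]_2\,d\mu$ is negligible.

Write $\Delta_1H=b+e$ and $\Delta_2H=b+e+e'$. By Lemma 3.2(a), $|e|\lesssim\rho^{2-2\epsilon}d$ and $|e'|\le o(1)\rho^2d$. Note that $u_2Zu_1-u_1Zu_2=\frac12(sZt-tZs)$. So every term of $\mathcal R$ containing $e$ also contains $s$ or a derivative of $s$. After all derivatives have been moved off $e$ and $e'$, their contributions are negligible. The remaining part of $Z$ is $2b'\Xi$. Hence, up to negligible terms,
$$\mathcal R=\int\big((\Delta_0V)s^2+2b's\,\Xi t\big)\,d\mu.\tag{3.6}$$

By Lemma 3.2(a), the Hessian term in (3.3) is at least
$$\int\Big(4h''|\nabla_-s|^2+h''|\nabla_+t|^2+4h''\nabla_-s\cdot\nabla_+t+c\rho^2d\,h'\sum_j|\nabla_j^\perp u_j|^2\Big)d\mu.\tag{3.7}$$
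For the cross term, put $Y=(\nabla_+t,-\Pi^{-1}\nabla_+t)$. Then $Ys=2\nabla_-s\cdot\nabla_+t$ and $Yd=-2\Xi t$. The mixed second derivatives cancel in the divergence of $Y$, so
$$e^{-H}\operatorname{div}(e^HY)=(T_1-T_2)t+O(\rho^{2-2\epsilon}d\,[t]_1).$$
Up to negligible terms, the cross term therefore equals
$$\int\big(-2h''s\,(T_1-T_2)t+4h'''s\,\Xi t\big)d\mu .$$
Since $\frac14\|(T_1-T_2)t\|^2\le\sum\|T_iu_j\|^2$ and $b\ge3h''$,
$$\int2h''|s|\,|(T_1-T_2)t|\,d\mu\le\frac89\sum\|T_iu_j\|^2+\frac32\int h''b\,s^2\,d\mu.\tag{3.8}$$

Finally, let $W=\frac12\nabla d$. Then $Wd=1$, $|Ws|\le|\nabla_-s|$ and $\operatorname{div}W\ge(n-1)/d$. Expanding $\int h''(Ws+0.9h's)^2d\mu\geq0$ and integrating by parts gives
$$4\int h''|\nabla_-s|^2d\mu\ge\int\big(3.6\,h''b+0.36\,h''h'^2+3.6\,h'h'''\big)s^2\,d\mu.\tag{3.9}$$

We insert (3.6)–(3.9) into (3.3). The coefficient of $h''bs^2$ is $3.6-2-1.5>0$. We now fix $\lambda$ so large that the terms containing $h'''$, $b'$ and $\Delta_0b$ are absorbed. Up to negligible terms, this gives $Q(u)\geq c\,\mathcal G$, where
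$$\mathcal G=\sum\|T_iu_j\|^2+\int\Big(h''(s^2+|\nabla_+t|^2)+\rho^2d\,h'\sum_j|\nabla^\perp_ju_j|^2\Big)d\mu .$$

By (3.4), $\int h''[s]_2^2d\mu\lesssim\mathcal G$. Applying (3.5) to $u_j$ cut off to $\{d\geq d_0\}$, and using (3.4), we get
$$\int\omega_j[u_j]_2^2\,d\mu\lesssim\mathcal G+\int\rho^2|u|^2d\mu .$$
In coordinates $\Pi=I+O(\rho^{1-\epsilon}d)$, so
$$|\rho\,\partial_+u_2|\lesssim|\nabla_+t|+|\nabla s|+\rho^{1-\epsilon}d\,|\nabla u_2|.$$
Absorbing the negligible terms, we arrive at
$$\mathcal E(u)+\int h''s^2d\mu\lesssim Q(u)+\int\rho^{2-2\epsilon}[u]_1^2\,d\mu.\tag{3.10}$$

To restore $\varphi$ and $\tilde q$, apply (3.10) to $e^{(\varphi-H)/2}u$. By Lemma 3.2(b), the errors are bounded by $o(1)\mathcal E(u)$ and a multiple of the last integral. So (3.10) holds for the original weight and operators. By (3.4), the identity $u_1=s-u_2$ and the bound $\rho^{2-2\epsilon}\le o(1)h''$, we may replace $[u]_1^2$ in (3.10) by $u_2^2$.

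**(e) Conclusion.** Split $u$ with a cutoff in $\tau$ that varies on $[1,2]$. The commutators are $O(\rho^{0.9}[u]_1)$ and are supported where $\omega_j\asymp\rho^{1.1}$, so they can be absorbed.

If $g$ is only $C^{1,1}$, approximate it in $C^1$ by smooth metrics with comparable $C^{1,1}$ bounds, keeping $\tilde q$ fixed. The weights converge in $C^1_{\rm loc}$, and in $C^2_{\rm loc}$ on $\{\tau>1\}$. On $\{\tau<2\}$ they all satisfy $\Delta_j\varphi=b(d)+o(1)\omega_2^{1/2}$, and so does the limit. Thus the estimate passes to the limit with an error $o(1)\mathcal E(u)$, which is absorbed. ∎

Identity (3.3) for a single Euclidean variable, together with the calculation in (3.9), also gives
$$\int_{\mathbb R^n}h''(|\xi|)\,v^2e^{h(|\xi|)}d\xi\lesssim\int_{\mathbb R^n}|\Delta v|^2e^{h(|\xi|)}d\xi,\qquad v\in C_c^\infty(\mathbb R^n).\tag{3.11}$$

### 3.3. Harmonic moments

We now remove the last term in Proposition 3.3. From here on, covariant derivatives refer to $g$.

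Let $\mathcal H_k$ be the space of homogeneous harmonic polynomials of degree $k$, with the Fischer product $\langle P,P'\rangle=P(\partial)P'$ and its norm $|P|$. The adjoint of $\partial_i:\mathcal H_{k+1}\to\mathcal H_k$ is
$$\pi_iP=\xi_iP-\frac{|\xi|^2\partial_iP}{n+2k-2}.$$
We have $\sum_i|\partial_iP|^2=k|P|^2$ and
$$\langle\pi_iP,\pi_jP'\rangle=\delta_{ij}\langle P,P'\rangle+\langle\partial_jP,\partial_iP'\rangle-\tfrac2{n+2k-2}\langle\partial_iP,\partial_jP'\rangle.\tag{3.12}$$

Using the orthonormal frame $g^{-1/2}$, we regard $\mathcal H_k$ as a bundle over $(B,g)$ and set $X_+=\sum_i\pi_i\nabla_i$. Weighted estimates for this operator are known from tensor tomography [20], and related estimates are used in [18].

**Lemma 3.4.** *For compactly supported $H^1$-sections $p$ of $\mathcal H_k$, uniformly in $k\geq0$,*
$$(k+1)^2\int\rho^{2-2N-2k}|p|^2dV_g\lesssim\int\rho^{2-2N-2k}|X_+p|^2dV_g .$$

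*Proof.* Put $W=2(k+N-1)\psi$ and $v_j=\nabla_jp+(\nabla_jW)p$. Two integrations by parts turn the right side into
$$\int e^W\Big(\sum_{i,j}\langle\pi_iv_j,\pi_jv_i\rangle+\sum_{i,j}\nabla_{ij}^2W\langle\pi_ip,\pi_jp\rangle+O\big(\epsilon_0(k+1)^2\big)|p|^2\Big)dV_g,$$
where the error comes from the curvature. By (3.12), the first sum is at least $\big(1-\frac{2k}{n+2k-2}\big)\sum|v_j|^2\ge0$. Moreover $\sum|\pi_ip|^2\asymp(k+1)|p|^2$, and $\nabla^2W\ge c(k+1)g$ by (3.1). ∎

**Proposition 3.5.** *For $u\in C_c^\infty(B\times B)^2$,*
$$\int\rho_2^{2-2\epsilon}u_2^2\,d\mu\le C\int\rho_2^{-2\epsilon}|A_1u_1+A_2u_2|^2d\mu+o(1)\,\mathcal E(u).$$

*Proof.* Define $f_1,f_2$ and $m$ by
$$u_j=\rho_j^{-2}(\rho_1\rho_2)^{(n+2)/2}f_j,\qquad m=\mathcal L_xf_1+\mathcal L_yf_2 .\tag{3.13}$$
Then $A_1u_1+A_2u_2=(\rho_1\rho_2)^{(n+2)/2}m$. Write $\rho=\rho(y)$, and let
$$|f|_{y,*}^2=\rho^{n-2}\int\rho_1^2f^2e^HdV_g(x)$$
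be the norm dual to $|\cdot|_y$. Let $z(y)$ be the sum of $|\rho^{-1}\omega_2^{1/2}f_2|_{y,*}$ and the norms, over $\{\tau\le1\}$, of
$$f_1,\qquad\rho D_yf_2,\qquad\rho^\epsilon(1+d)^{-1}\partial_+f_2,\qquad\rho^{-n-1}T_1u_2 .$$
Then $\int\rho^{2-2N+2\epsilon}z^2dy\lesssim\mathcal E(u)$. It therefore suffices to prove
$$\int\rho^{2-2N}|f_2|_{y,*}^2\,dy\lesssim\int\rho^{-2N}|\rho^2m|^2_{y,*}\,dy+\int\rho^{2-2N+2.9\epsilon}z^2\,dy.\tag{3.14}$$
In this proof, $\lessapprox$ denotes a bound up to a factor $C\rho^{-C_n\epsilon}$, where $C_n$ depends only on $n$.

**(a) Definition of the moments.** Fix an even, nonnegative mollifier $\eta$ supported in $B$, and put
$$Jf(y)=\int f\big(y+\rho(y)^{0.7}t\big)\,\eta(t)\,dt.\tag{3.15}$$
With $\Gamma$ the Christoffel symbols of $g$, define approximate normal coordinates
$$v(x,y)=x-y+\tfrac12(J\Gamma)(y)(x-y,x-y)\in T_yB .$$
Put $\xi=v/\rho$ and $k_0=\rho^{-5\epsilon}$. We work near $y$, in the region $|\xi|\le3k_0^2$. Since $|\Gamma-J\Gamma|\lesssim\rho^{0.7}$, Taylor expansion gives
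$$|g(y)(D_xv,D_xv)-g(x)|+|\nabla_yv+I|\lessapprox\rho^{1.7},\qquad|\nabla_x^2v|+|\nabla_y^2v|\lessapprox\rho^{0.7}.\tag{3.16}$$
In this region we also have $\big|d-|\xi|\big|\lessapprox\rho$.

Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\zeta=\chi(|\xi|/k_0^2)$. Define sections $p_k$ of $\mathcal H_k$ by
$$\langle p_k(y),P\rangle=\int\zeta\,P(v)\,f_2(x,y)\,dV_g(x).$$
Define $m_k$ in the same way from $m$.

Let $\nu_k|P|$ be the norm of $P\in\mathcal H_k$ in $L^2_h:=L^2(e^{-h(|\xi|)}d\xi)$. Then
$$\nu_k^2=\frac{|\partial B|}{n(n+2)\cdots(n+2k-2)}\int_0^\infty r^{2k+n-1}e^{-h(r)}dr.$$
Since $h'\asymp1$ on $[1,\infty)$, we have $\nu_{k+1}^2\asymp(k+1)\nu_k^2$. For a small fixed $c_0$, the interval $r\le c_0k$ contributes a fraction at most $2^{-k}$ of this integral. If $R\geq C(k+1)$, the interval $r\ge R$ contributes a fraction $O(e^{-cR})$.

Put $\hat p_k=|p_k|/(\nu_k\rho^k)$ and $\hat m_k=\rho^2|m_k|/(\nu_k\rho^k)$. Bessel's inequality gives $\sum\hat m_k^2\lesssim|\rho^2m|_{y,*}^2$.

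**(b) The moments control the kernel.** We claim that
$$|f_2|_{y,*}^2\lesssim\sum_{k<k_0}\hat p_k^2+\rho^{4.9\epsilon}z^2,\qquad\sum_{k\ge k_0}\hat p_k^2\lesssim\rho^{4.9\epsilon}z^2.\tag{3.17}$$

Regard $U=\rho^{n-2}\rho_1^2e^Hf_2$ as a function of $\xi$. Then $\hat p_k$ is the norm of the projection onto $\mathcal H_k\subset L^2_h$ of a function $(1+O(\rho^{1/2}))\zeta U$ that does not depend on $k$.

The term $T_1u_2$ in $z$ shows that $\rho^2\mathcal LU$ has $L_h^2$-norm $O(\rho z)$ in our region. Let $\zeta'=\chi(2|\xi|/(c_0k_0))$. By (3.16) and interior estimates, $\|\Delta_\xi(\zeta'U)\|_{L^2_h}\lesssim z/k_0$. By (3.11) and duality, there is $V$ with $\Delta_\xi V=\Delta_\xi(\zeta'U)$ and
$$\|V\|_{L^2_h}^2\lesssim k_0^{\epsilon-1}z^2 .$$
Thus $\zeta'U$ lies within $Ck_0^{-0.49}z$ of the harmonic functions in $L^2_h$. Its projection onto the degrees $k\geq k_0$ is exponentially small, because it is supported in $|\xi|\le c_0k_0$. The part $(1-\zeta')f_2$ has norm $O(k_0^{-1/2}z)$, by the definition of $z$. This proves (3.17).

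**(c) The equation for the moments.** Let $k\le3k_0$. In the derivative of $p_k$, write $D_yf_2=\partial_+f_2-D_xf_2$ and integrate by parts in $x$. Since $|\partial_+v|\lesssim|v|$, this gives
$$|p_k|+|\nabla p_k|\lessapprox\nu_k\rho^kz.\tag{3.18}$$

Now test $m=\mathcal L_xf_1+\mathcal L_yf_2$ against $\Phi=\zeta P(v)$ with $P\in\mathcal H_{k+1}$, and use
$$\Phi\,\Delta_yf_2=\Delta_y(\Phi f_2)-2\operatorname{div}_y(f_2\nabla_y\Phi)+f_2\Delta_y\Phi .$$
Terms with derivatives of $\zeta$ are exponentially small in $k_0^2$. By (3.16) and the harmonicity of $P$,
$$|\Delta p_{k+1}+2X_+p_k-m_{k+1}|\lessapprox\nu_{k+1}\rho^{k+0.7}z,\tag{3.19}$$
where $\Delta$ is the connection Laplacian.

Apply Lemma 3.4 to $J(\chi_kp_k)$, where $\chi_k=\chi(k/k_0)$, and divide by $\nu_{k+1}^2$. The weight of that lemma varies by a bounded factor on each relevant averaging ball, so $J$ is uniformly bounded in the weighted norm. There are three errors:

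- replacing $J(\chi_kp_k)$ by $\chi_kp_k$;
- commuting $J$ with $X_+$;
- the term $J(\chi_k\Delta p_{k+1})$, in which we move one derivative onto the kernel of $J$.

By (3.18), the first two are $\lessapprox\rho^{0.7}$ and the third is $\lessapprox\rho^{0.3}$, relative to local averages of $\nu_{k+1}\rho^kz$. Also $|D\chi_k|\lesssim\rho^{-\epsilon}$, and $D\chi_k$ vanishes where $k<k_0$. Using (3.19) and summing over $k$, we get
$$\int\rho^{2-2N}\sum_{k<k_0}\hat p_k^2\,dy\lesssim\int\rho^{-2N}\sum_k\hat m_k^2\,dy+\int\rho^{2-2N}\Big(\rho^{-2\epsilon}\sum_{k\ge k_0}\hat p_k^2+\rho^{0.6-C_n\epsilon}z^2\Big)dy.$$
For small $\epsilon$, this and (3.17) imply (3.14). ∎

*Proof of Theorem 3.1.* By density we may assume that $F(y)U=\int f_2^0(x,y)U(x)\,dV_g(x)$ with $f_2^0\in C_c^\infty(B\times B)$. The annihilator of $\mathcal U$ is the closure of $\mathcal LC_c^\infty(B)$. Hence we can choose $f_1^0\in C_c^\infty(B\times B)$ so that, for $m=\mathcal L_xf_1^0+\mathcal L_yf_2^0$, the integral $\int\rho^{-2N}|\rho^2m|_{y,*}^2dy$ is arbitrarily close to the right side of the assertion.

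Define $u^0$ from $f^0$ by (3.13). Let $u$ be the projection of $u^0$ onto the orthogonal complement, in $L^2(\mu)^2$, of
$$\{(A_2v,-A_1v):v\in C_c^\infty(B\times B)\}.$$
Since $A_1$ and $A_2$ commute,
$$A_1u_1+A_2u_2=(\rho_1\rho_2)^{(n+2)/2}m,\qquad T_2u_1-T_1u_2=0 .$$
Moreover, the kernel $f_2$ corresponding to $u_2$ still represents $F(y)$ for almost every $y$.

This system is elliptic, since its principal symbol has determinant $-|\xi_1|^4-|\xi_2|^4$. Its coefficients of order two, one and zero are $C^{1,1}$, Lipschitz and bounded, respectively. Friedrichs mollification and interior estimates give $\int[u]_2^2\,d\mu<\infty$.

We may therefore apply Propositions 3.3 and 3.5 to $u$ multiplied by cutoffs in $\psi(x)-R_1$ and $\psi(y)-R_2$. The first two $\tilde g$-derivatives of these cutoffs are $O(\rho_j^{1-\epsilon})$. Letting $R_1\to\infty$ and then $R_2\to\infty$, we obtain
$$\int\rho^{2-2N}|F|_y^2\,dy\le\int\rho^{2-2N}|f_2|^2_{y,*}\,dy\lesssim\int\rho^{-2N}|\rho^2m|_{y,*}^2\,dy .$$
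The derivatives of $F$ are controlled by interior $H^2$ estimates on balls of radius $\rho$, on which the norms $|\cdot|_y$ are equivalent. ∎

### 3.4. Higher integrability

Put $A_y=g(y)^{1/2}$. The next lemma goes back to Bers [3].

**Lemma 3.6.** *Fix $\bar k$, and let $\epsilon_0$ be small in terms of $\bar k$. For $y\in B_{1/2}$ and $P\in\mathcal H_k$, $k\le\bar k$, there is a solution $U_yP$ of $\mathcal LU=0$ in $B$, linear in $P$, with*
$$|U_yP(x)-P(A_y(x-y))|\lesssim|P|\,|x-y|^{k+1-\epsilon}.$$
*If $V$ is a solution on $B(y,\ell)\subset B$ with $|V|\le1$, then there are $P_k\in\mathcal H_k$ with $|P_k|\lesssim1$ and*
$$\Big|V-\sum_{k\le\bar k}\ell^{-k}U_yP_k\Big|\lesssim(|x-y|/\ell)^{\bar k}\quad\text{on }B(y,\ell).$$

*Proof.* We may take $y=0$ and $g(0)=I$. Fix $p>n$. Say that $f$ has order $t$ if its $L^p$-means over $B_r$ are $O(r^t)$. For solutions and potentials, we also require the $j$th derivatives to have order $t-j$ for $j\le2$.

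For noninteger $t>0$, the Laplacian has a bounded right inverse from order $t-2$ to order $t$. It is obtained by subtracting from the Newton kernel its Taylor polynomial of degree $\lfloor t\rfloor$. The operator $\mathcal L-\Delta$ maps order $t$ to order $t-1$ with norm $O(\epsilon_0)$. A Neumann series with $t=k+1-\epsilon$ gives $U_yP$.

For the expansion, rescale to $\ell=1$. If a solution $V$ has order $k-\epsilon$, then $\Delta V$ has order $k-1-\epsilon$. So $V$ is a harmonic function plus a term of order $k+1-\epsilon$. Subtracting a suitable $U_yP_k$ raises its order to $k+1-\epsilon$, and we iterate. ∎

Let $y_0\in B_{1/4}$, $\rho=\rho(y_0)$ and $B'=B(y_0,\rho^\epsilon)$. By (3.1), $\rho(y)\asymp\rho$ on $B'$. Let $E$ be a second-order operator with bounded coefficients and Lipschitz leading coefficients. Constants may now depend on these bounds.

**Proposition 3.7.** *Let $F\in H^2(B';\mathcal U^*)$. Assume that the coefficients of $E$ are $O(\rho)$ on $\operatorname{supp}F$, and that*
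$$\int_{B'}\big(|F|_y^2+|\rho DF|_y^2\big)dy\lesssim1,\qquad|\rho^2(\mathcal L+E)F|_y\lesssim\rho .$$
*Let $U\in\mathcal U$. Suppose that all $F(y)$ vanish on a subspace $\mathcal A\subset\mathcal U$, and that the following holds for every $y\in B'$:*

*(i) for each $P\in\mathcal H_1$ there is $V\in\mathcal A$ with $|V-P(A_y(x-y))|\lesssim|P|\,|x-y|^2$;*

*(ii) there are $V\in\mathcal A$ and $P_y\in\mathcal H_2$ with $|P_y|\lesssim1$ and $|U-V-P_y(A_y(x-y))|\lesssim|x-y|^{3-\epsilon}$.*

*Then $w(y)=F(y)U$ satisfies*
$$\|w\|_{W^{1,n/\epsilon}(\frac12B')}\lesssim\rho^{2-(n+5)\epsilon}.$$

*Proof.* Interior estimates for $y\mapsto F(y)V$ on balls of radius $\rho$ give, after slightly shrinking $B'$,
$$|F|_y+|\rho DF|_y\lesssim\rho^{-n/2}.\tag{3.20}$$
Put $\ell=\rho^{1-\epsilon}$, and fix $\bar k$ with $\epsilon(\bar k-1)\ge n+2$. Define
$$\|V\|_y=\sup_B\frac{|V(x)|}{(1+|x-y|/\ell)^{\bar k+1}},\qquad M(y)=\sup_{V\in\mathcal U,\ \|V\|_y\le1}\big(|F(y)V|+\ell|DF(y)V|\big).$$
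By (3.2), $\|M\|_{L^2}\lesssim\rho^{-\epsilon}$ and $M\lesssim\rho^{-n}$. We call a function an *error* if it is $O(\rho^{1-2\epsilon}(M+1))$.

**(a) Reduction to finitely many functions.** Let $\mathcal P=\bigoplus_{k\le\bar k}\mathcal H_k$ and $U^\ell_yP=\sum\ell^{-k}U_yP_k$. Take a partition of unity $\eta_j$ at scale $\ell$, with centers $y_j$, and set
$$\Phi_yP=\sum_j\eta_j(y)\,U^\ell_{y_j}\big[P\big(\cdot+A_{y_j}(y_j-y)/\ell\big)\big]\in\mathcal U .$$
With $N_iP=(A_ye_i)\cdot\nabla P$, Lemma 3.6 gives
$$\|\Phi_yP-P(A_y(\cdot-y)/\ell)\|_y+\|\ell\partial_{y_i}\Phi_yP+\Phi_yN_iP\|_y\lesssim\ell^{1-\epsilon}|P|.\tag{3.21}$$
Consider the $\mathcal P^*$-valued functions $\mathbf c=F\Phi$ and $\mathbf b_i=\ell(\partial_iF)\Phi$. By (3.21),
$$\mathbf b_i=\ell\partial_i\mathbf c+\mathbf cN_i+O(\ell^{1-\epsilon}M).\tag{3.22}$$

Suppose that a solution $V$ has $\|V\|_y\lesssim1$ and $|V|\lesssim(|x-y|/\ell)^{\bar k-1}$ on $B(y,\ell)$. Then $|V|_y\lesssim\rho^{n+2}$ by (3.2). So $FV$ and $\ell(DF)V$ are $O(\rho)$, by (3.20). This applies to the remainder in Lemma 3.6, and to $U_y^\ell P$ for $P$ homogeneous of degree $\bar k-1$ or $\bar k$. Using (3.21) and (3.22), we conclude that
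$$M\lesssim|\mathbf c|+\ell|D\mathbf c|+1,\tag{3.23}$$
and that $\ell D\mathbf c_{\bar k}$ is an error. Here $\mathbf c_k$ denotes the component of degree $k$.

**(b) An elliptic system.** Apply $\ell^2(\mathcal L+E)F$ to $\Phi_yP$. Use (3.21), (3.22) and the identity $g^{ij}N_iN_j=0$ on $\mathcal P$. This gives
$$\ell^2\partial_i(g^{ij}\partial_j\mathbf c)+2\ell g^{ij}(\partial_j\mathbf c)N_i=e_0+\ell\operatorname{div}e_1,\qquad\ell D\mathbf c_{\bar k}=e_2,$$
where $e_0,e_1,e_2$ are errors. For $g=I$ and $\ell=1$, the symbol of this system is
$$\mathcal S(\xi)\mathbf c=\Big(\big(-|\xi|^2\mathbf c_k+2i(\xi\cdot\pi)\mathbf c_{k-1}\big)_{0\le k\le\bar k},\ i\xi\,\mathbf c_{\bar k}\Big),\qquad \mathbf c_{-1}=0.$$
By (3.12), $|(\xi\cdot\pi)P|\ge|\xi||P|$. Downward induction on $k$ for $|\xi|\le1$, and upward induction for $|\xi|\geq1$, yield
$$|\mathcal S(\xi)\mathbf c|\gtrsim|\xi|(1+|\xi|)|\mathbf c| .$$
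Hence $\xi_i\mathcal S^\dagger$ and $\xi_i\xi_j\mathcal S^\dagger$ are Mikhlin multipliers, where $\mathcal S^\dagger=(\mathcal S^*\mathcal S)^{-1}\mathcal S^*$.

The terms containing $g-I$ can be absorbed, and a cutoff at scale $\rho^\epsilon$ produces only further errors. So, for $2\le p\le n/\epsilon$ and concentric balls $O\Subset O'\subset B'$ with fixed ratios of radii,
$$\|D\mathbf c\|_{L^p(O)}\lesssim\rho^{-\epsilon}\big(\|M\|_{L^p(O')}+1\big).\tag{3.24}$$
Insert (3.24) into (3.23), and iterate $n+1$ times on nested balls, starting from $M\lesssim\rho^{-n}$. This gives
$$\|M\|_{L^p(O)}\lesssim\|\mathbf c\|_{L^p(O')}+1.$$
By (3.24) and Sobolev's inequality, we can now lower $1/p$ by $1/(2n)$ at the cost of a factor $\rho^{-\epsilon}$. After at most $n$ steps,
$$\|M\|_{L^{n/\epsilon}(\frac12B')}+\|D\mathbf c\|_{L^{n/\epsilon}(\frac12B')}\lesssim\rho^{-(n+2)\epsilon}.$$

**(c) Use of the subspace $\mathcal A$.** By (ii) and (3.21), $|w|\lesssim\ell^2M$ and
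$$\ell\partial_iw=\ell^2\mathbf b_iP_y+O(\ell^{3-\epsilon}M).$$
By (i), $|\mathbf cN_iP_y|\lesssim\ell^{1-\epsilon}M$. Thus (3.22) gives $|Dw|\lesssim\ell^2|D\mathbf c|+\ell^{2-\epsilon}M$, and the assertion follows. ∎

## 4. Uniqueness and monotonicity tests

### 4.1. The local case

We first show that equality of conductivities, up to a change of variables, continues across a hypersurface.

**Theorem 4.1.** *For every matching pair there is a bi-Lipschitz map $\Psi$, defined near $0$ and equal to the identity on $\{x_n\le0\}$, with $\Psi_*\gamma_1=\gamma_2$.*

The proof is given at the end of this subsection. We start by normalizing the geometry.

Apply Lemma 2.4, and make a linear change of variables, preserving the half-spaces, so that $\gamma_1(0)=I$. Replace $\gamma_j$ by $\gamma_j(r\,\cdot)$ and the kernels by $r^{n-2}G_j(r\,\cdot,r\,\cdot)$, where $r$ is small. Then pull everything back to $B$ by the inversion
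$$\iota(y)=-2e_n+4\,\frac{y+2e_n}{|y+2e_n|^2}.$$
The upper half-space corresponds to the ball $D=B(-e_n,1)$. So the conductivities and the Green operators now agree on $O=B\setminus\overline D$. The strictly convex function $\vartheta(y)=|y+2e_n|^2$ satisfies
$$\vartheta(0)=4,\qquad\vartheta(y)\le4-|y|^2\ \text{ on }\overline D.\tag{4.1}$$
The regularity bounds and the estimate $|G_j(x,y)|\lesssim|x-y|^{2-n}$ are uniform in $r$. All constants in this subsection are independent of small $r$.

The next lemma is a form of the cross theorem for separately harmonic functions, cf. [18].

**Lemma 4.2.** *Let $Y\subset B\setminus\{0\}$ be compact and $\{i,j\}=\{1,2\}$. There is $r_Y>0$ with the following property. For every finite measure $f$ on $Y$, the function $G_if|_{O\cap B_{r_Y}}$ extends to a solution $v$ of $L_jv=0$ in $B_{r_Y}$, and $|v|\lesssim\|f\|$.*

*Proof.* Let $\|f\|=1$. Choose $s<1/4$ with $Y\cap\overline{B_{3s}}=\emptyset$. Put $R=B\setminus\overline{B_{2s}}$, and fix a closed ball $Y_0\subset R\cap O$. By (2.2), bounded $L_i$-solutions $u$ in $R$ satisfy
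$$|\langle f,u\rangle|\lesssim2^l\sup_{Y_0}|u|+2^{-\theta l}\sup_R|u|,\qquad l\geq0.$$
The Hahn–Banach theorem gives measures $f_l$ on $Y_0$ with $\|f_l\|\lesssim2^l$ and $|\langle f-f_l,u\rangle|\lesssim2^{-\theta l}\sup_R|u|$.

The functions $v_l=G_jf_l$ are $L_j$-solutions of size $O(2^l)$ in $B_s$, and they equal $G_if_l$ on $B_s\cap O$. Taking $u=G_i(x,\cdot)$ shows that $|v_l-G_if|\lesssim2^{-\theta l}$ on $B_s\cap O$.

Since $O\supset B^+$, we can apply (2.2) to $v_{l+1}-v_l$ successively on $B_s,B_{s/2},\dots$, with the same exponent at each scale. For some $\theta_1\in(0,1)$ this gives
$$\sup_{B_{2^{-k}s}}|v_{l+1}-v_l|\le C_k\,2^{-\theta l(1-\theta_1^k)}\,2^{l\theta_1^k}.$$
For a large fixed $k$ the right side is summable in $l$. We take $v=\lim v_l$. ∎

**Lemma 4.3.** *There are $r_0\in(0,\frac18)$, $\eta\in(0,r_0^2/24)$ and a linear map $\mathcal T$ from $L_1$-solutions in $B$ to $L_2$-solutions in $B_{r_0}$ such that $\mathcal Tu=u$ on $O\cap B_{r_0}$ and $|\mathcal Tu|\lesssim\|u\|_{C^1(B_{3/4})}$. Moreover,*
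$$|\mathcal Tu(y)|\lesssim\|u\|_{C^1(B_{3/4}\cap\{\vartheta\le4-\eta\})}\qquad\text{if }y\in B_{r_0},\ \vartheta(y)\le4-r_0^2/8.\tag{4.2}$$

*Proof.* Let $\chi_1\in C_c^\infty(B_{3/4})$ equal $1$ on $B_{1/2}$. Then $\chi_1u=G_1f$ with $f=L_1(\chi_1u)$. Lemma 4.2 provides $r_0$ and $\mathcal Tu$. By unique continuation, $\mathcal T$ is well defined and linear.

Now let $y\in Y=\overline{B_{r_0}}\cap\{\vartheta\le4-r_0^2/8\}$. By Lemma 4.2, $G_2(\cdot,y)|_O$ continues to $B_{r_Y}$ as an $L_1$-solution. Choose $\eta$ with $3\eta<\min(r_Y^2,r_0^2/8)$. By (4.1) we obtain a uniformly bounded $L_1$-solution $k_y$ on $B\cap\{\vartheta>4-3\eta\}$ that equals $G_2(\cdot,y)$ at the points of $O$.

Let $\chi_2$ vanish for $\vartheta\le4-2\eta$ and equal $1$ for $\vartheta\ge4-\eta$. The contribution of $(1-\chi_2)f$ to $\mathcal Tu(y)$ satisfies (4.2), by Lemma 4.2. The source $\chi_2f$ is supported in $O$, so its contribution is
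$$G_2(\chi_2f)(y)=\int\chi_2k_y\,L_1(\chi_1u)\,dx=\int\big([L_1,\chi_2]k_y\big)\,\chi_1u\,dx .$$
This also satisfies (4.2). ∎

*Proof of Theorem 4.1.* Put $N=1+\alpha/8$. Fix $\epsilon\le\alpha/(12(n+6))$ and then $\epsilon_0$, both as small as Section 3 requires.

**(a) The operators.** Write $\gamma_1=\mathfrak c\,g^{-1}$ with $\mathfrak c=(2/|y+2e_n|)^{2(n-2)}$. Then $g\to I$ in $C^{1,1}$ as $r\to0$. With $a=\mathfrak c^{1/2}(\det g)^{-1/4}$, put
$$\mathcal LU:=-(a/\mathfrak c)\,L_1(U/a)=(\Delta_g+q)U,\qquad q=-\Delta_ga/a .$$
Since $\mathfrak c^{1/2}$ is harmonic, $q\to0$ uniformly. So Section 3 applies for small $r$.

After an affine normalization, the common coordinates $X$ converge to $\iota$ in $C^{2,\alpha'}$ for every $\alpha'<1$. Let
$$\nabla_X^2u=\sum_{i,j}(\partial_{X^i}\partial_{X^j}u)\,dX^i\otimes dX^j .$$
Since $L_jX=0$, we have $-L_ju=\gamma_j:\nabla_X^2u$. Define
$$\varkappa=\frac n{\operatorname{tr}(\gamma_1^{-1}\gamma_2)},\qquad\delta=\varkappa\gamma_2-\gamma_1,\qquad EU=(a/\mathfrak c)\,\delta:\nabla_X^2(U/a).$$
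Then $(\mathcal L+E)(au)=0$ is equivalent to $L_2u=0$. The tensor $\delta$ is uniformly Lipschitz, vanishes on $O$, and is bounded in $C^{1,\alpha}(\overline D\cap B)$. Also $\|\delta\|_\infty\to0$ as $r\to0$.

In the coordinates $X$, the equation $L_1u=0$ has nondivergence form, with coefficients tending to $I$ in $C^{1,\alpha'}$. Solve it on a larger ball with boundary data from a basis of $\mathcal H_2$. We obtain solutions $u_l$ that converge to these polynomials in $C^{3,\alpha'}$ on $X(\overline B)$. Hence the tensors $\nabla_X^2u_l$ are bounded in $C^{1,\alpha}$, and they span, uniformly, the symmetric tensors annihilated by $\gamma_1$. Since $\operatorname{tr}(\gamma_1^{-1}\delta)=0$, the functions $U_l=au_l$ satisfy
$$|\delta|\lesssim\sum_l|EU_l|,\qquad\|EU_l\|_{C^{1,\alpha}(\overline D\cap B)}\lesssim1.\tag{4.3}$$

**(b) The weights.** For $\kappa\ge1$ put $t_0=4-\eta/2$ and
$$\Theta_\kappa(t)=\log\int_0^\kappa e^{s(t-t_0)}ds,\qquad\psi_\kappa=C_*+\frac3\epsilon\Big(\Theta_\kappa(\vartheta)-\log(1-|y|^2)\Big).$$
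The function $\Theta_\kappa$ is increasing, convex, and uniformly bounded below on $[1,9]$. Its derivatives are cumulants of an exponential density on $[0,\kappa]$. Hence
$$|\Theta_\kappa^{(j)}(t)|\lesssim\min\big(\kappa,(t_0-t)_+^{-1}\big)^j\lesssim e^{j\Theta_\kappa(t)},\qquad j=1,2,3.$$
So all $\psi_\kappa$ are admissible for a large fixed $C_*$. They are bounded, uniformly in $\kappa$, on compact subsets of the convex set $B\cap\{\vartheta<t_0\}$. As $\kappa\to\infty$, they tend to infinity on a fixed neighborhood of $0$.

**(c) Improvement of a bound.** Let $\chi\in C_c^\infty(B_{r_0})$ equal $1$ on $B_{r_0/2}$. Write $\rho=e^{-\psi_\kappa}$, and suppose that
$$|\delta|\le\rho^N\quad\text{on }\operatorname{supp}\chi.\tag{4.4}$$
Define
$$F(y)U=\chi(y)\big(a\,\mathcal T(U/a)-U\big)(y),\qquad U\in\mathcal U .$$
Restriction maps $\mathcal U$ boundedly into $L^\infty(B_{0.9})$, so it is Hilbert–Schmidt into $L^2(B_{0.9})$. Lemma 4.3 and interior estimates then give $F\in H^2(B;\mathcal U^*)$. By unique continuation, $F(y)$ vanishes on $\mathcal A=a\operatorname{span}(1,X^1,\dots,X^n)$. Furthermore,
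$$\big((\mathcal L+E)F\big)U=-\chi EU+[\mathcal L+E,\chi]\big(a\,\mathcal T(U/a)-U\big).\tag{4.5}$$

Schauder estimates for $U/a$ give $|\rho^2EU(y)|\lesssim|\delta(y)|\,|U|_y$. The last term of (4.5) is supported in $\overline D\cap\operatorname{supp}D\chi$. By (4.1) and (b), $\rho\gtrsim1$ on this set. By (4.2) and interior estimates, that term is $O(|U|_y)$ there, uniformly in $\kappa$. Therefore
$$|\rho^2(\mathcal L+E)F|_y\lesssim\rho^N.$$
The coefficients of $E$ are $O(\rho^N)=o(1)\rho$ on $\operatorname{supp}F$. So $EF$ can be absorbed in Theorem 3.1, and we obtain
$$\int\big(|F|_y^2+|\rho DF|_y^2\big)dy\lesssim1.$$

Fix $y_0\in\overline D\cap\operatorname{supp}\chi$, and now let $\rho=\rho(y_0)$. Taylor expansion in the coordinates $X$ verifies conditions (i) and (ii) of Proposition 3.7 for $U=U_l$. By that proposition and (4.5), on $B(y_0,\rho^\epsilon/2)$ we have
$$\chi EU_l=\operatorname{div}\mathbf e+e,\qquad\|\mathbf e\|_{L^{n/\epsilon}}+\|e\|_{L^{n/\epsilon}}\lesssim\rho^{2-(n+5)\epsilon}.$$

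Take a smooth kernel with integral one and vanishing first moments, compactly supported in a narrow cone about $-e_n$. Scale it by $R=\rho^{2/(2+\alpha)}$ and translate it to $y_0$. Its support then lies in $D\cap B(y_0,\rho^\epsilon/2)$. Testing against it and using (4.3), we get
$$|\chi EU_l(y_0)|\lesssim R^{1+\alpha}+R^{-1-\epsilon}\rho^{2-(n+5)\epsilon}\lesssim\rho^{1+\alpha/4}.$$
At points of $\overline D\cap\operatorname{supp}\chi$ with $\chi\neq1$, we have $\rho\gtrsim1$. Hence $|\delta|\lesssim\rho^{1+\alpha/4}$ on all of $\operatorname{supp}\chi$, and consequently
$$|\delta|\le C\|\delta\|_\infty^{\,1-N/(1+\alpha/4)}\rho^N\le\tfrac12\rho^N\quad\text{on }\operatorname{supp}\chi.\tag{4.6}$$
The last inequality holds for all sufficiently small $r$, independently of $\kappa$.

**(d) Conclusion.** Fix such an $r$, small enough that (4.4) holds for $\kappa=1$. The maximum of $|\delta|e^{N\psi_\kappa}$ over $\operatorname{supp}\chi$ is continuous in $\kappa$. By (4.6), it never lies in $(\frac12,1]$. So (4.4) holds for every $\kappa$, and letting $\kappa\to\infty$ gives $\delta=0$ near $0$.

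Thus $\gamma_1=\varkappa\gamma_2$ near $0$. From $L_1X=L_2X=0$ we get $\gamma_2\nabla\varkappa\cdot\nabla X^i=0$ for all $i$. So $\varkappa$ is constant near $0$, and it equals $1$ on $O$. Undoing the changes of variables proves the theorem. ∎

### 4.2. The global case

Let $\sigma_0\in C^{1,1}(\overline\Omega)$ and $\sigma\in C^{1,\alpha}(\overline\Omega)$ be conductivities, where $0<\alpha<1$.

**Theorem 4.4.** *We have $\Lambda(\sigma)=\Lambda(\sigma_0)$ if and only if $\sigma=\Psi_*\sigma_0$ for a bi-Lipschitz homeomorphism $\Psi$ of $\overline\Omega$ with $\Psi|_S=\mathrm{id}$. In that case $\Psi$ can be taken to be a $C^{2,\alpha}_{\rm loc}$ diffeomorphism of $\Omega$.*

**Theorem 4.5.** *Let $K\subset\Omega$ be compact, with $\Omega\setminus K$ connected, and assume that (1.1) holds for some $\beta>0$. Then there is a $C^{2,\alpha}_{\rm loc}$ diffeomorphism $\Psi$ of $\Omega\setminus K$ onto an open subset of $\Omega$ on which $\sigma=\Psi_*\sigma_0$. It extends continuously to $\partial\Omega$, with $\Psi|_S=\mathrm{id}$.*

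**Example 4.6.** Let $\sigma_0=I$. A $C^{1,\alpha}$ conductivity is indistinguishable on $S$ from the homogeneous one exactly when it is a transformation medium $\Psi_*I$ with $\Psi|_S=\mathrm{id}$. No smallness or sign of $\sigma-I$ is required.

*Proof of Theorem 4.5.*

**(a) Green operators.** Choose a small ball $B_*$ centered on $S$, with $\overline{B_*}\cap\partial\Omega\subset S$. Put $M=\Omega\cup B_*$ and $O_0=B_*\setminus\overline\Omega$. Extend $\sigma_0$ to a $C^{1,1}$ conductivity on $\overline M$, and set $\sigma=\sigma_0$ on $O_0$. Let $G_0,G_2:H^1(M)^*\to H^1(M)$ be the solution operators of the coercive forms
$$\int_M\gamma\nabla u\cdot\nabla v\,dx+\int_{\partial B_*\setminus\overline\Omega}uv\,ds$$
for $\gamma=\sigma_0$ and $\gamma=\sigma$, respectively.

For a source $f\in H^1(O_0)^*+L^2(S)$, let $g_0,g_2\in H^1(\Omega)^*$ be the boundary currents of $G_0f|_\Omega$ and $G_2f|_\Omega$. They annihilate all functions that are constant on $S$. So they lie in the closure of $L^2_\diamond(S)$, to which (1.1) extends. Write $Rg=\nabla u^g_{\sigma_0}|_K$. For two sources $f,f'$, Green's formula and the polarized form of (1.1) give
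$$|\langle f',(G_2-G_0)f\rangle|=|\langle g_0',(\Lambda(\sigma)-\Lambda(\sigma_0))g_2\rangle|\le\beta\|Rg_0'\|\,\|Rg_2\| .$$
By symmetry, this implies $\|(G_2-G_0)f\|_{H^1(O_0)}\lesssim\|Rg_0\|$. The difference $g_2-g_0$ is a bounded linear function of $(G_2-G_0)f|_{O_0}$, so $\|Rg_2\|\lesssim\|Rg_0\|$.

Hence the symmetric form on the left equals $\langle Rg_0',ZRg_0\rangle$ for a bounded self-adjoint operator $Z$ on $L^2(K)^n$. With $\nabla_Ku=\nabla u|_K$, set
$$G_1=G_0+G_0\nabla_K^*Z\nabla_KG_0.$$
This is a Green operator for $\sigma_0$ on $M_1=M\setminus K$. For $f\in C_c^\infty(O_0)$, we have $G_1f=G_2f$ on $O_0\cup S$.

**(b) Identification of points.** As in [11, 18], let $I_j(x)$ be the functional $f\mapsto G_jf(x)$ on $C_c^\infty(O_0)$. Boundary Hölder regularity shows that $I_1$ is weakly continuous on $\overline M\setminus K$, and $I_2$ on $\overline M$.

Both maps are injective. Indeed, suppose that $I_j(x)=I_j(x')$ with $x\neq x'$. As in Lemma 2.2(b), unique continuation gives $G_jf(x)=G_jf(x')$ for all sources supported away from $x$ and $x'$, and also away from $K$ if $j=1$. Apply this to the source of a cutoff function that is supported near $x$ and equals, near $x$, a local solution of the homogeneous boundary problem with value $1$ at $x$. This gives a contradiction.

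Thus $\Psi=I_2^{-1}\circ I_1$ is continuous and injective on the relatively closed subset of $\overline M\setminus K$ where it is defined. It is the identity on $\overline{O_0}\cup S$.

Consider the points of $M_1$ near which $\Psi$ is defined, bi-Lipschitz, and satisfies $\Psi_*\sigma_0=\sigma$. Let $W$ be the component of this open set that contains $O_0$. We record two facts.

- On $W$, the operator $G_1$ agrees with the pullback of $G_2$. For a source in $W$, the difference of the two potentials is a solution in $W$. It vanishes on $O_0$ by symmetry, and hence everywhere.
- Suppose that a bi-Lipschitz map $\tilde\Psi$ from a ball in $M_1$ into $M$ satisfies $\tilde\Psi_*\sigma_0=\sigma$, and agrees with $\Psi$ on a nonempty open subset of $W$ and on the part of the ball in $O_0$. Then $I_1=I_2\circ\tilde\Psi$ by unique continuation, so the ball lies in $W$.

**(c) Continuation.** Flattening $\partial\Omega$ and applying Theorem 4.1 shows that $B_*\cap\partial\Omega\subset W$. Suppose that $W\ne M_1$. Then there is a point $p\in\partial W\cap(\Omega\setminus K)$ on the boundary of a ball contained in $W$.

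By Lemma 2.2(b), there is $\mathbf f\in C_c^\infty(O_0)^n$ such that $X_j=G_j\mathbf f$ satisfies $\det DX_1(p)\ne0$. By injectivity, $\Psi(p)\notin\overline{O_0}\cup S$. On $W$ we have $X_1=X_2\circ\Psi$, so (2.1) gives $\det DX_2(\Psi(p))\neq0$. On $\partial\Omega\setminus S$, the Neumann condition forces $\det DX_2=0$. Hence $\Psi(p)\in\Omega$.

It follows that $X_2^{-1}\circ X_1$ is a $C^{2,\alpha}$ diffeomorphism near $p$ that agrees with $\Psi$ on $W$. Pull back $\sigma$ and $G_2$ by this map, and flatten the touching sphere. The result is a matching pair. Theorem 4.1 and the second fact in (b) give $p\in W$, which is a contradiction.

Thus $W=M_1$. The local formula $\Psi=X_2^{-1}\circ X_1$ gives the stated regularity. By (2.1), $\Psi$ has a continuous extension to $\partial\Omega$. By the continuity in (b), this extension is the identity on $S$. ∎

*Proof of Theorem 4.4.* If $\sigma=\Psi_*\sigma_0$ with $\Psi|_S=\mathrm{id}$, a change of variables in the weak formulation gives $\Lambda(\sigma)=\Lambda(\sigma_0)$.

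Conversely, apply the preceding proof with $K=\emptyset$. It yields a continuous injective map $\Psi:\overline\Omega\to\overline\Omega$ for which $\Psi(\Omega)$ is open in $\Omega$. The determinant argument in (c), with the roles of $X_1$ and $X_2$ exchanged, shows that no point of $\partial\Omega\setminus S$ is mapped into $\Omega$. Points of $S$ are fixed. So $\Psi(\Omega)$ is also closed in $\Omega$, and $\Psi$ is onto. By (2.1) it is bi-Lipschitz. ∎

### 4.3. Remarks

The change of variables in Theorem 4.5 cannot be avoided. If $\tilde\sigma$ equals $\sigma_0$ outside $K$, then the matrix version of the monotonicity estimate in [8] shows that $\tilde\sigma$ passes the test (1.1) for large $\beta$. So does $\Psi_*\tilde\sigma$ for every bi-Lipschitz homeomorphism $\Psi$ of $\overline\Omega$ that fixes $S$.

The two regularity assumptions have different roles. The $C^{1,1}$ bound on $\sigma_0$ bounds the curvature of $g$, so that a convex $\psi$ makes $\tilde g$ negatively curved. The exponent $\alpha>0$ is needed for the interpolation leading to (4.6), which must improve a bound of order $\rho^N$ with $N>1$. For a Lipschitz conductivity $\sigma$, this step is exactly critical.

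## Appendix. The distance function

*Proof of Lemma 3.2 and of (3.2).* By (3.1), $\nabla_g^2\psi\ge g/4$. The sectional curvature of $\tilde g$ on a plane $P$ is
$$\rho^2\big(\sec_g(P)-\operatorname{tr}_P\nabla_g^2\psi-|\nabla_g\psi|^2+|(\nabla_g\psi)_P|^2\big).$$
This gives the curvature bounds. The function $\rho^{-0.95}$ is proper and $1$-Lipschitz for $\tilde g$. So $\tilde g$ is complete, and $(B,\tilde g)$ is a Cartan–Hadamard manifold. Hessian comparison gives the bound on $\nabla_j^2d$.

The Lipschitz bound also shows that $\rho$ is comparable to $\rho(y)$ on balls of $\tilde g$-radius $C\rho(y)^{-0.9}$ about $y$, and that
$$\rho(x)\le(1+d)^2\rho(y),\qquad|x-y|\lesssim(1+d)^3\rho(y).$$
Volumes of balls grow at exponential rate $o(1)$, while $h$ grows linearly. This proves (3.2), also for $g\in C^{1,1}$ by approximation.

Let $\mathsf c:[0,d]\to B$ be the geodesic from $x$ to $y$, and let $Y$ be the Jacobi field with end values $\xi_1^\perp,\xi_2^\perp$. The second variation formula gives
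$$\nabla^2H(\xi,\xi)=h''\,(\xi d)^2+h'\int_0^d\big(|Y'|^2-\sec(\dot{\mathsf c},Y)|Y|^2\big)dt.\tag{A.1}$$

**The region $\tau\le3$.** Here $\rho^{2-2\epsilon}d^2=o(1)$. In a parallel frame, Jacobi fields differ from their affine interpolants by a relative error of this size. Hence $\int|Y|^2\gtrsim d\sum|\xi_j^\perp|^2$. Also $\int|Y'|^2\ge|\xi_1^\perp-\Pi\xi_2^\perp|^2/d$ and $h'/d\ge h''$. So (A.1) gives the Hessian bound in (a).

The bound on $\nabla\Pi$ follows by integrating the curvature along the geodesic, and the bounds on $\Delta_jd$ follow by comparison. Summing the index forms over an orthonormal basis gives
$$\Delta_2d=\frac{n-1}d-\int_0^d(t/d)^2\operatorname{Ric}(\dot{\mathsf c},\dot{\mathsf c})\,dt+O(\rho^{4-4\epsilon}d^3).$$
The same formula holds for $\Delta_1d$ with $1-t/d$ in place of $t/d$.

The Ricci tensor of $\tilde g$ is the sum of $\operatorname{Ric}_g$, which has $\tilde g$-norm $O(\epsilon_0\rho^2)$, and terms in $\psi$ whose covariant derivatives are $O(\rho^{3-3\epsilon})$. Its oscillation along the geodesic is therefore $o(1)\rho^2$. This proves the bound on $\Delta_1d-\Delta_2d$.

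**The region $\tau\ge1/4$.** Here $d\gtrsim\rho_j^{-0.9}$ for both $j$. Restrict the integral in (A.1) to the two end segments of lengths $c\rho_j^{-0.9}$. On each of them,
$$\int\big(|Y'|^2+\rho_j^2|Y|^2\big)dt\gtrsim\rho_j^{1.1}|\xi_j^\perp|^2 .$$
Hence $\nabla^2H(\xi,\xi)\gtrsim\sum_j\rho_j^{1.1}|\xi_j^\perp|^2$. The index lemma, with test fields supported on these segments, and Rauch's theorem give
$$|\nabla_j^2H|\lesssim\rho_j^{0.9},\qquad|\nabla_1\nabla_2H|\lesssim1/d\lesssim\min(\rho_1,\rho_2)^{0.9}.\tag{A.2}$$

With $J$ as in (3.15), let $H^\sharp=J_xJ_yH$, and define
$$\varphi=\phi+H+\chi_0(\tau)(H^\sharp-H).$$
Here $\chi_0$ vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$.

Near a given point, use the coordinates $x/\rho_1$ and $y/\rho_2$, with the factors $\rho_j$ frozen. The Christoffel symbols are $O(\rho_j^{1-\epsilon})$, and their derivatives are $O(\rho_j^{2-2\epsilon})$. So (A.2) also holds for coordinate derivatives.

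The maps $x\mapsto x+\rho(x)^{0.7}t$ move points by $O(\rho^{-0.3})$ in these coordinates. Their differentials are $I+O(\rho^{0.7-\epsilon})$, and their second covariant derivatives are $O(\rho^{1.7-2\epsilon})$. The chain rule therefore transfers the lower Hessian bound from $H$ to $H^\sharp$, with an error $o(1)\sum\rho_j^{1.1}|\xi_j|^2$. It also shows that $H^\sharp$ satisfies (A.2). Since the mollifier is even,
$$|H^\sharp-H|\lesssim\rho_1^{0.3}+\rho_2^{0.3},\qquad|\nabla(H^\sharp-H)|\lesssim\rho_1^{0.6}+\rho_2^{0.6}.$$
This proves (b).

A third derivative of $H^\sharp$ in the variable $j$ can be placed on the kernel of $J$, which gains a factor $\rho_j^{0.3}$. By (A.2),
$$|\nabla_j\Delta_jH^\sharp|\lesssim\rho_j^{1.2},\qquad|\nabla_i\Delta_jH^\sharp|\lesssim\min(\rho_1,\rho_2)^{0.9}\rho_j^{0.3}\le(\rho_1\rho_2)^{0.6}\quad(i\ne j).$$
Finally, $\phi$ has no mixed derivatives, and $|\nabla^2\phi|+|\nabla\Delta\phi|\lesssim\rho_2^{2-2\epsilon}$. This proves (c). ∎

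## References

1. G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, *The stability for the Cauchy problem for elliptic equations*, Inverse Problems 25 (2009), 123004.
2. K. Astala, M. Lassas and L. Päivärinta, *Calderón's inverse problem for anisotropic conductivity in the plane*, Comm. Partial Differential Equations 30 (2005), 207–224.
3. L. Bers, *Local behavior of solutions of general linear elliptic equations*, Comm. Pure Appl. Math. 8 (1955), 473–496.
4. P. Caro and K. M. Rogers, *Global uniqueness for the Calderón problem with Lipschitz conductivities*, Forum Math. Pi 4 (2016).
5. T. Daudé, N. Kamran and F. Nicoleau, *On nonuniqueness for the anisotropic Calderón problem with partial data*, Forum Math. Sigma 8 (2020).
6. H. Garde, D. Johansson and T. Zacharopoulos, *Direct reconstruction of anisotropic self-adjoint inclusions in the Calderón problem*, arXiv:2509.10994.
7. B. Haberman and D. Tataru, *Uniqueness in Calderón's problem with Lipschitz conductivities*, Duke Math. J. 162 (2013), 497–516.
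8. B. Harrach and M. Ullrich, *Monotonicity-based shape reconstruction in electrical impedance tomography*, SIAM J. Math. Anal. 45 (2013), 3382–3403.
9. L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965), 89–152.
10. H. Kang and K. Yun, *Boundary determination of conductivities and Riemannian metrics via local Dirichlet-to-Neumann operator*, SIAM J. Math. Anal. 34 (2003), 719–735.
11. M. Lassas, T. Liimatainen and M. Salo, *The Poisson embedding approach to the Calderón problem*, Math. Ann. 377 (2020), 19–67.
12. M. Lassas and G. Uhlmann, *On determining a Riemannian manifold from the Dirichlet-to-Neumann map*, Ann. Sci. École Norm. Sup. 34 (2001), 771–787.
13. J. M. Lee and G. Uhlmann, *Determining anisotropic real-analytic conductivities by boundary measurements*, Comm. Pure Appl. Math. 42 (1989), 1097–1112.
14. Y.-H. Lin, *The anisotropic Calderón problem: rigidity near the Euclidean metric*, arXiv:2609.17261.
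15. W. Littman, G. Stampacchia and H. F. Weinberger, *Regular points for elliptic equations with discontinuous coefficients*, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43–77.
16. M. Liu, *Boundary measurements and unique continuation for scalar Hölder conductivities*, arXiv:2612.10207.
17. S. Muñoz-Thon and P. Stefanov, *Local rigidity of conformally Euclidean metrics for the anisotropic Calderón problem*, arXiv:2609.13400.
18. OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, 2026, github.com/openai/math.
19. OpenAI, *Nonuniqueness for bounded measurable scalar conductivities in three dimensions*, preprint, 2026, github.com/openai/math.
20. G. P. Paternain and M. Salo, *Carleman estimates for geodesic X-ray transforms*, Ann. Sci. École Norm. Sup. 56 (2023).
21. J. Sylvester and G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987), 153–169.
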